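\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb,stmaryrd}

\theoremstyle{plain}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Cor}[Lem]{Corollary}
\newtheorem{Thm}[Lem]{Theorem}
\theoremstyle{definition}
\newtheorem{Rk}[Lem]{Remark}
\newtheorem{Def}[Lem]{Definition}

\makeatletter
\let\c@equation\c@Lem
\makeatother
\renewcommand{\theequation}{\theLem}

\DeclareMathOperator*{\colim}{colim}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\LT}{\mathrm{LT}}
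\newcommand{\dR}{\mathrm{dR}}
\newcommand{\dlog}{d\log}

\begin{document}

\title[Galois extensions of the $K(n)$-local sphere]{The rational homotopy of the Galois extensions of the $K(n)$-local sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 55P42, 55Q51; Secondary 14G22, 11S37}

\begin{abstract}
Fix a prime $p$ and a height $n$. We compute the rational homotopy ring of $E_n^{hU}$ for every open subgroup $U$ of the extended Morava stabilizer group: it is that of the $K(n)$-local sphere, with scalars extended to an unramified extension of $\Q_p$. This determines, rationally, the coefficients in the $E_2$-term of the Davis-Lawson descent spectral sequence for the sphere. For $n\geq 2$ and $(n,p)\neq(2,2)$, we also show that an invertible $K(n)$-local spectrum has nonzero rational homotopy exactly when it has the Morava module of a suspension of the sphere or of its Gross-Hopkins dual. Finally, we express the cuspidal part of the rational stabilizer cohomology of the rings of level structures in terms of the de Rham cohomology of the Lubin-Tate tower. The main step is a bound on torsion that is uniform along the Bruhat-Tits building.
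\end{abstract}
\maketitle

\section{Introduction}

Fix a prime $p$ and a height $n\geq 1$. We write $K(n)$ for Morava $K$-theory and $E_n$ for the Lubin-Tate spectrum, so that
\[\pi_0(E_n)=W(\F_{p^n})\llbracket u_1,\dots,u_{n-1}\rrbracket.\]
The extended Morava stabilizer group is
\[G_n=S_n\rtimes\mathrm{Gal}(\F_{p^n}/\F_p),\]
where $S_n$ is the unit group of the maximal order in the division algebra $D$ of invariant $1/n$ over $\Q_p$.

To an open subgroup $U$ of $G_n$, Devinatz and Hopkins \cite{DH} attach a commutative ring spectrum $E_n^{hU}$. When $U$ is normal, this is a Galois extension of $L_{K(n)}(S^0)$ with group $G_n/U$ \cite{Rognes}. The union of these extensions,
\[F_n=\colim_{N\vartriangleleft_o G_n}E_n^{hN},\]
is a discrete $G_n$-spectrum, and the descent spectral sequence of Davis and Lawson \cite{DL}, in the case of the sphere, is
\begin{equation}\label{DLss}
H^s_c(G_n;\pi_t(F_n))\Longrightarrow\pi_{t-s}(L_{K(n)}(S^0)).
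\end{equation}
The colimit is not $K(n)$-localized, and $F_n$ is very different from $E_n$. As far as we know, the coefficients $\pi_\ast(F_n)$ have not been computed for any $n\geq2$, even rationally. Our main result gives the rational answer at all heights and primes.

\begin{Thm}\label{main}
Let $U$ be any open subgroup of $G_n$, and let $k_U\subset\F_{p^n}$ be the subfield that it fixes. There is an isomorphism of graded rings
\[\Q\otimes\pi_\ast(E_n^{hU})\cong W(k_U)\otimes_{\Z_p}\Lambda_{\Q_p}(\zeta_1,\dots,\zeta_n),\qquad|\zeta_i|=1-2i,\]
where the classes $\zeta_i$ come from $L_{K(n)}(S^0)$. For each $t$ there is a $c$ such that $p^c\pi_t(E_n^{hU})$ is finitely generated over $\Z_p$. In the colimit,
\[\Q\otimes\pi_\ast(F_n)\cong W(\F_{p^n})\otimes_{\Z_p}\Lambda_{\Q_p}(\zeta_1,\dots,\zeta_n),\]
and $S_n$ acts trivially on this ring.
\end{Thm}

The proof works equally well over any finite extension of $\F_{p^n}$. By the computation of the Galois group in \cite[Theorem 10.9]{Mathew}, it therefore covers every connected finite Galois extension of the $K(n)$-local sphere. The closest earlier results are the following:
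\begin{itemize}
\item[(a)] for $n=1$ the theorem is classical, and \cite{DL} records that $\pi_{-1}(F_1)=\Q_p$;
\item[(b)] the case $U=G_n$ is the theorem of Barthel, Schlank, Stapleton and Weinstein \cite[Theorem A]{BSSW}, which we use as an input;
\item[(c)] Ragimov \cite{Ragimov} extends (b) to the $L_{K(n)}(S^0)$-valued cochains on $\pi$-finite spaces; and
\item[(d)] the preprint \cite{OpenAI} proves that each $\pi_t(L_{K(n)}(S^0))$ is finitely generated over $\Z_p$. We do not use this, and the corresponding statement for open subgroups is false (Remark \ref{infinite}).
\end{itemize}

Our second result concerns Hopkins' Picard group of invertible $K(n)$-local spectra \cite{HMS}. For $n\geq2$, its algebraic part has rank two over $\Z_p$ \cite{Pic}. Let $I_n$ be the Brown-Comenetz dual of the $n$th monochromatic layer of the sphere; it is invertible by \cite{HG,Strickland}. By the Morava module of $X$ we mean the graded $\pi_\ast(E_n)$-module $\pi_\ast(L_{K(n)}(E_n\wedge X))$ with its $G_n$-action.

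\begin{Thm}\label{picard}
Suppose that $n\geq2$ and $(n,p)\neq(2,2)$, and let $X$ be an invertible $K(n)$-local spectrum. Then $\Q\otimes\pi_\ast(X)\neq0$ if and only if the Morava module of $X$ is isomorphic to that of $S^k$ or of $\Sigma^kI_n$, for some integer $k$.
\end{Thm}

If $2p-2\geq\max\{n^2,2n+2\}$, an invertible spectrum is determined by its Morava module \cite[Theorem 5]{HG}. In this range, up to suspension, exactly two invertible spectra have nonzero rational homotopy.

Theorem \ref{main} says that no nontrivial representation of $S_n$ occurs in $\Q\otimes\pi_\ast(F_n)$. Such representations do appear when the sphere is replaced by a classifying space. Let $A_m$ be the ring that classifies deformations over $W(\overline{\F}_p)$ with a Drinfeld level $p^m$ structure, and let $\LT_m$ be its rigid generic fiber. These are the rings that occur in the character theory of \cite{HKR}. Put $K=\GL_n(\Z_p)$. We call a finite-dimensional $\Q_p$-representation $\tau$ of $\GL_n(\Z/p^m)$ \emph{cuspidal} if $\tau^{K\cap\mathbf N}=0$ whenever $\mathbf N$ is the unipotent radical of a proper parabolic subgroup of $\GL_n(\Q_p)$.

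\begin{Thm}\label{cuspidal}
Let $n\geq2$, let $\tau$ be cuspidal, and let $U$ be open in $S_n$. There is an isomorphism of graded vector spaces
\[\bigl(H^\ast_c(U;A_m)\otimes\tau\bigr)^K\cong\bigl(H^\ast_{\dR}(\LT_m)\otimes\tau\bigr)^{U\times K}\otimes H^\ast(\mathfrak{gl}_1\times\mathfrak{gl}_{n-1};\Q_p),\]
compatible with restriction and conjugation in $U$.
\end{Thm}

The cuspidal de Rham cohomology on the right is known to realize the Jacquet-Langlands correspondence when $m=1$ \cite{Junger} and when $n=2$ \cite{CDN}. Remark \ref{BV} explains the consequence for $B(\Z/p)^n$. A different, $\ell$-adic, relation between that correspondence and Lubin-Tate spectra is studied in \cite{SS}.

As in \cite{BSSW}, we use the isomorphism between the Lubin-Tate and Drinfeld towers to exchange the action of $S_n$ for an action of $K$. For the full stabilizer group this leads to Drinfeld's symmetric space, and \cite{BSSW} works with its semistable model. For an open subgroup it leads to a Drinfeld covering, in general wildly ramified, and our argument uses no model of that covering. We cut it into affinoids indexed by the simplices of the building. A theorem of Fargues \cite{Fargues} lets us move each piece back to the Lubin-Tate side, where we show that a nontrivial irreducible smooth representation of $S_n$ contributes only torsion (Section \ref{sec:newton}).

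There are infinitely many pieces, so the essential point is to bound this torsion uniformly. Far out in the building, the stabilizers of the pieces degenerate to a group of triangular matrices, and Drinfeld's space lies inside the open orbit of a Borel subgroup. We use this to reduce all the bounds to a single one (Theorem \ref{uniform}). Sections \ref{sec:lazard} and \ref{sec:towers} set up the argument, and the three theorems are proved in Sections \ref{sec:main}, \ref{sec:picard} and \ref{sec:cuspidal}.

A word on conventions: because of (a), we assume from now on that $n\geq2$. We normalize $v(p)=1$ and $|x|=p^{-v(x)}$. A \emph{lattice} in a Banach space is an open bounded $\Z_p$-submodule. An \emph{isogeny} is a map whose kernel and cokernel are killed by a power of $p$. For a family of groups, maps or lattices, \emph{uniformly} means that one power of $p$ serves for the whole family; that power may depend on the cohomological degree.

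\section{Comparing group and Lie algebra cohomology in families}\label{sec:lazard}

Let $\fg$ be either $M_n(\Q_p)$ or $D$, viewed both as an algebra and as a Lie algebra, and let $\fh\subset\fg$ be a $\Z_p$-order. We write $C^\ast(-;-)$ for the Chevalley-Eilenberg complex.

\begin{Def}
Let $a\geq1$, and let $\Gamma=1+p^{a+2}\fh$ act on a $p$-complete torsion-free $\Z_p$-module $M$. We call $M$ \emph{$(\fh,a)$-analytic} if the Lie algebra $p^a\fh$ acts on $M$ in such a way that $\exp(Y)$ acts as $\sum_kY^k/k!$ for all $Y\in p^{a+2}\fh$.
\end{Def}

This property is preserved when $\fh$ shrinks or $a$ grows. The next result is a version of Lazard's comparison \cite{Lazard}; see \cite{HKN} for related integral statements. What we need from it is that the constant is independent of $\fh$ and $M$.

\begin{Thm}\label{lazard}
For an $(\fh,a)$-analytic module $M$, there is a map
\[H^\ast(p^a\fh;M)\longrightarrow H^\ast_c(\Gamma;M)\]
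whose kernel and cokernel are killed by $p^{2n^2}$. It is natural in $M$ and for automorphisms of the pair $(\fh,M)$.
\end{Thm}

\begin{proof}
Put $\fg_0=p^a\fh$, choose a basis $Y_1,\dots,Y_{n^2}$, and let $P$ be the $p$-completed enveloping algebra of $\fg_0$. Since $\fg_0/p$ is abelian, $P/p$ is the polynomial ring on the $Y_i$. The exponential defines a ring map $\Z_p\llbracket\Gamma\rrbracket\to P$.

Give $1+p^{a+k}x$, for $x\in\fh\smallsetminus p\fh$, the valuation $k$. This is a $p$-valuation on $\Gamma$ with abelian associated graded, and the elements $\gamma_i=\exp(p^2Y_i)$ form an ordered basis. By \cite[III.2.3.3]{Lazard}, the associated graded ring of $\Z_p\llbracket\Gamma\rrbracket$ is polynomial over $\F_p$ on the symbol of $p$, in degree one, and the symbols of the $\gamma_i-1$, in degree two. By \cite[V.2.1.1]{Lazard}, the Koszul complex on the latter symbols lifts to a finite free resolution $F_\bullet$ of $\Z_p$, of length $n^2$. Filtration $k$ maps into $p^kP$, and $\gamma_i-1$ maps to $p^2Y_i$ modulo $p^3$. Hence the differential of $P\otimes_{\Z_p\llbracket\Gamma\rrbracket}F_\bullet$ is $p^2\partial$, where $\partial$ reduces modulo $p$ to the Koszul differential on the $Y_i$.

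The module $I=\mathrm{Hom}_{\Z_p}(P,M)$ has two commuting actions of $\fg_0$:
\[(Y\ast f)(x)=f(xY),\qquad(Y\cdot f)(x)=Yf(x)-f(Yx).\]
Let $\Gamma$ act by exponentiating the second. For the first action, $I$ is coinduced, so $C^\ast(\fg_0;I)$ is a $\Z_p$-split resolution of the $\Gamma$-module $M$. The $\Gamma$-invariants of $I$ are the $P$-linear maps, so the $\Gamma$-invariants of this resolution form the complex $C^\ast(\fg_0;M)$. This gives the map of the theorem. By the hypercohomology spectral sequence, it suffices to show that $p^2$ kills $H^j_c(\Gamma;I)$ for $1\leq j\leq n^2$.

These groups are the cohomology of $\mathrm{Hom}_P(P\otimes F_\bullet,I)$ with differential $p^2\partial$. With differential $\partial$, the reduction of this complex modulo $p$ computes $\mathrm{Ext}^\ast_{P/p}(P/p,M/p)$, which vanishes in positive degrees. The terms are $p$-complete and torsion-free, so $\partial$ is itself exact in positive degrees. The claim follows.
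\end{proof}

\begin{Rk}\label{rational}
Suppose that $V=M[1/p]$ is a representation of a compact open subgroup $H$ of $\fh^\times$ containing $\Gamma$. Then $\Gamma$ acts trivially on $H^\ast(\fg;V)$, and
\[H^\ast_c(H;V)\cong H^\ast(\fg;V)^H.\]
This rational statement is well known. Such an isomorphism is also obtained by differentiating locally analytic cochains, which respects cup products \cite{Tamme,RJRC}.
\end{Rk}

\begin{Lem}\label{ghost}
\textup{(i)} A continuous map of complexes of Banach spaces that is zero on cohomology induces, on subcomplexes of lattices that it preserves, a map on cohomology that is killed in each degree by a power of $p$.

\textup{(ii)} Let $C_0\to\cdots\to C_k$ be maps of complexes with compatible filtrations having at most $k$ steps. If each map is killed by $p^c$ on the cohomology of each graded piece, then the composite is killed by $p^{kc}$ on cohomology.
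\end{Lem}

\begin{proof}
For (i), the map $C\to C'$ sends $\ker(d)\subset C^i$ to $\mathrm{im}(d)\cong C'^{\,i-1}/\ker(d)$. This is a map of Banach spaces with closed graph, so it is bounded. For (ii), $p^c$ times each map moves a cohomology class one step deeper in the filtration.
\end{proof}

\section{Passing from the Lubin-Tate tower to the Drinfeld tower}\label{sec:towers}

Put $W=W(\overline{\F}_p)$, $L=W[1/p]$ and $A=W\llbracket u_1,\dots,u_{n-1}\rrbracket$. Let $\mathbf F$ be the universal deformation over $A$, and let $\LT$ be the generic fiber of $\mathrm{Spf}(A)$. Let $\cH\subset\mathbb P^{n-1}_L$ be the complement of the $\Q_p$-rational hyperplanes, and set
\[G=\{g\in\GL_n(\Q_p):\det(g)\in\Z_p^\times\}.\]
Cohomology with coefficients in $\cO$ or $\cO^+$ means pro-\'etale cohomology of the completed sheaves. The cohomology of a quotient stack $[Z/H]$, with $H$ profinite, is that of the simplicial object $Z\times H^\bullet$. We write $\chi$ for the cyclotomic character and $\varepsilon$ for the degree one class defined by $\log\chi$.

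We use four facts from $p$-adic geometry.

\smallskip
(I) Let $\cM\to\LT$ be the $K$-torsor of bases of the Tate module $T_p\mathbf F$. The action of $S_n\times K$ on $\cM$ extends to $S_n\times G$. The line in the Hodge-Tate sequence
\begin{equation}\label{HT}
0\to\mathrm{Lie}(\mathbf F)\otimes\cO(1)\to\cO^n\to\omega_{\mathbf F^\vee}\otimes\cO\to0
\end{equation}
defines a $G$-equivariant map $\pi\colon\cM\to\cH$, and $\pi$ is a pro-\'etale $S_n$-torsor. This is the theorem of Faltings and Fargues \cite{FGL}, in the form given in \cite[Theorem 7.2.3]{SW}.

\smallskip
(II) There is an \'etale map $\LT\to\mathbb P^{n-1}_L$ that is equivariant for $S_n\subset(D\otimes L)^\times\cong\GL_n(L)$ \cite{GH}.

\smallskip
(III) The natural $S_n$-equivariant map $A\otimes\Lambda(\varepsilon)\to R\Gamma(\LT;\cO^+)$ of condensed complexes has a cofiber whose cohomology is killed by a power of $p$ \cite[Sections 3.9 and 6]{BSSW}. Therefore, if $U\subset S_n$ is open and acts continuously and semilinearly on a finite free $A$-module $M$, then
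\begin{equation}\label{ball}
H^\ast_c(U;M)[1/p]\otimes\Lambda(\varepsilon)\cong H^\ast([\cM/(U\times K)];M\otimes_A\cO^+)[1/p].
\end{equation}

\smallskip
(IV) Let $X$ be an affinoid over a finite extension $L'$ of $L$, obtained from a torus by rational localizations and finite \'etale covers. All the affinoids below are of this kind. Let $m\in\Z$, or let $m\in\Z_p$ if $\mu_{p^2}\subset L'$, and write $(m)$ for the twist by $\chi^m$. For a profinite set $T$, there are natural $\cO(X)$-linear isomorphisms
\[H^j(X\times T;\cO(m))\cong\begin{cases}\mathrm{Map}_c(T,\Omega^m(X))&\text{if }m\in\{0,\dots,\dim X\}\text{ and }j\in\{m,m+1\},\\0&\text{otherwise,}\end{cases}\]
and multiplication by $\varepsilon$ identifies the two nonzero groups. The map to this group from $H^j(X\times T;\cO^+(m))$ has a kernel of finite exponent, and its image is a lattice. This combines \cite[Lemma 5.5]{Hodge} and \cite[Proposition 3.23]{survey} with Tate's computation of Galois cohomology \cite[Section 3]{Tate}. Those results compute the cohomology, on the toric tower, by a complex of Banach spaces with closed images. One can then apply $\mathrm{Map}_c(T,-)$, and the integral assertion follows from the open mapping theorem.

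\smallskip
If a compact $p$-adic Lie group $H$ acts continuously on $X$, we apply (IV) to the spectral sequence
\begin{equation}\label{tworows}
E_1^{i,j}=H^j(X\times H^i;\cE)\Longrightarrow H^{i+j}([X/H];\cE).
\end{equation}
For $\cE=\cO$ it gives
\begin{equation}\label{affinoid}
H^\ast([X/H];\cO)\cong H^\ast_c(H;\cO(X))\otimes\Lambda(\varepsilon).
\end{equation}
Suppose instead that $\cE$ is commensurable with a finite sum of copies of $\cO^+(m)$. Then, up to isogeny, only the rows $j=m$ and $j=m+1$ can be nonzero, and each is a complex of continuous cochains with values in a lattice. The constants coming from (IV) do not depend on $H$: our groups are infinite, so $H^i$ is a point or a Cantor set.

\begin{Lem}\label{analytic}
If $\fh^\times$ acts continuously and $L'$-linearly on $X$, then $\cO^+(X)$ is $(\fh,a)$-analytic for all large $a$, and $\fg$ acts by derivations.
\end{Lem}

\begin{proof}
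The ring $\cO^+(X)$ is topologically of finite type, so for each $k$ an open subgroup acts trivially on $\cO^+(X)/p^k$. The action is thus continuous for the operator norm on $\cO(X)$. A continuous homomorphism of Banach Lie groups over $\Q_p$ is analytic \cite[III, \S8.1]{Bourbaki}, and near the identity it is the exponential of its derivative.
\end{proof}

Let $Q\subset\GL_n$ be the stabilizer of the last coordinate line, and let $\fq\subset\mathfrak{gl}_n(\Q_p)$ be its Lie algebra. Suppose that $X$ is equivariantly \'etale over $\mathbb P^{n-1}_L$, for a compact open subgroup of $\GL_n(\Q_p)$ or of $D^\times$. Then $\fg\otimes\cO_X$ surjects onto the tangent bundle, and the kernel is the homogeneous bundle of Lie algebras with fiber $\fq$. Since $Q$ is connected, it acts trivially on $H^\ast(\fq)$. So the Hochschild-Serre filtration for this kernel gives a natural multiplicative spectral sequence
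\begin{equation}\label{algebroid}
E_2^{i,j}=H^i_{\dR}(X)\otimes H^j(\fq)\Longrightarrow H^{i+j}(\fg;\cO(X)),
\end{equation}
in which the group acts trivially on $H^j(\fq)$. These Lie algebroids are familiar from Beilinson-Bernstein localization; for their use on the two towers, following Pan, see \cite{DRC}.

Now let $\cB$ be the building of $\GL_n(\Q_p)$. Its vertices are the homothety classes of lattices in $\Q_p^n$, and its points are the homothety classes of norms on the dual space. There is a continuous $G$-map $r\colon\cH\to\cB$ that sends $z$ to the norm $\ell\mapsto|\ell(z)|$. (Real-valued invariants of a point of an adic space are always evaluated at its rank one generalization.) Vertices have a type in $\Z/n$, and $G$ acts transitively on the vertices of each type. The vertex $x_0=[\Z_p^n]$ has type zero and stabilizer $K$.

The letter $\delta$ will always denote a rational number with $1-1/n<\delta<1$. For a vertex $x$, let $\cH(x,\delta)$ be the affinoid on which $|\ell(z)|\leq p^\delta|\ell'(z)|$ for all primitive linear forms $\ell,\ell'$ on a lattice representing $x$. Equivalently, the barycentric coordinate of $r(z)$ at $x$ is at least $1-\delta$. These affinoids cover $\cH$, and the nerve of the covering is $\cB$ \cite[Section 6]{Drinfeld}. For a simplex $\sigma$, put
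\[\cH(\sigma,\delta)=\bigcap_{x\in\sigma}\cH(x,\delta),\qquad\cM(\sigma,\delta)=\pi^{-1}(\cH(\sigma,\delta)).\]
Grouping the vertices by type gives a covering of $\cM$ by $n$ open sets that are stable under $S_n\times G$. For a sheaf $\cE$ on $[\cM/(U\times K)]$, we obtain a spectral sequence
\begin{equation}\label{cech}
E_1^{i,j}=\prod_{\sigma'}H^j([\cM(\sigma',\delta)/(U\times K_{\sigma'})];\cE)\Longrightarrow H^{i+j}([\cM/(U\times K)];\cE),
\end{equation}
where $\sigma'$ runs over representatives of the $K$-orbits of $i$-simplices and $K_{\sigma'}$ is the stabilizer. It is natural for decreasing $\delta$, and its abutment does not depend on $\delta$.

To compare the infinitely many factors, we translate them by $G$. Let $\fa_\sigma\subset M_n(\Q_p)$ be the order that preserves the lattices of $\sigma$. For a vertex $y$ of type zero, put
\[\fh_y=\fa_\sigma\cap\fa_y,\qquad H_y=\fh_y^\times,\qquad\Gamma_y=1+p^{a+2}\fh_y.\]
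Note that $[H_y:\Gamma_y]\leq p^{(a+2)n^2}$. If $g\in G$ carries $(\sigma,y)$ to $(\sigma',x_0)$, then the factor of (\ref{cech}) indexed by $\sigma'$ is
\begin{equation}\label{factor}
H^j([\cM(\sigma,\delta)/(U\times H_y)];g^\ast\cE).
\end{equation}

\begin{Def}\label{sector}
A \emph{sector} for $\sigma$ is an ordered basis $e_1,\dots,e_n$ of $\Q_p^n$ such that every lattice of $\sigma$ is spanned by multiples of the $e_i$, and $\bigoplus\Z_pe_i$ is one of them. A vertex $y$ of type zero \emph{lies in the sector} if $y=[\bigoplus p^{y_i}\Z_pe_i]$ with $y_1\leq\dots\leq y_n$.
\end{Def}

There are finitely many $G$-orbits of simplices, and the stabilizer $\fa_\sigma^\times$ moves any vertex into a given apartment containing $\sigma$. So the factors of (\ref{cech}) fall into finitely many families of the form (\ref{factor}), in each of which $\sigma$ and a sector are fixed and $y$ varies in the sector. We treat one family at a time, in the coordinates $e_i$. Then $pM_n(\Z_p)\subset\fa_\sigma\subset M_n(\Z_p)$, and:
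\begin{itemize}
\item $\fh_y$ is spanned by multiples of the matrix units $E_{ij}$, and it contains each $E_{ii}$;
\item the upper triangular part of $\fh_y$ is that of $\fa_\sigma$, so it is independent of $y$; and
\item for $i>j$, the $(i,j)$ entries of $\fa_y$ are divisible by $p^{y_i-y_j}$.
\end{itemize}

\section{Localizing over the space of Newton polygons}\label{sec:newton}

Put $u_0=p$ and $u_n=1$. At a point of $\LT$, the Newton polygon of the $p$-series of $\mathbf F$ is the lower convex hull of the points $(p^i,v(u_i))$. Let $\nu_i$ be its height at $p^i$. This gives a continuous $S_n$-invariant map
\[\nu=(\nu_1,\dots,\nu_{n-1})\colon\LT\longrightarrow\cN\subset\mathbb R^{n-1},\]
where $\cN$ denotes the image. The next lemma is part of Fargues' description of the two towers on skeleta \cite{Fargues}. We include a proof of the statement that we need.

\begin{Lem}\label{fargues}
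The map $\LT=\cM/K\to\cB/K$ induced by $r\pi$ is the composite of $\nu$ with a continuous map $\cN\to\cB/K$.
\end{Lem}

\begin{proof}
Consider a point with values in a complete algebraically closed field $C$. The dual of $T_p\mathbf F$ is, up to a Tate twist, the group of homomorphisms $\phi\colon\mathbf F\to\widehat{\mathbb G}_m$ over $\cO_C$. By the definition of (\ref{HT}), the norm given by $r\pi$ is $\phi\mapsto|\phi'(0)|$.

Let $\phi\neq0$. Since $\log(1+\phi)=\phi'(0)\log_{\mathbf F}$, the zeros of $\phi$ are torsion points, and they are simple. The series $\phi$ has integral coefficients and takes every value $\zeta-1$ with $\zeta\in\mu_{p^\infty}$, so its supremum on the open unit disc is $1$. Its Newton polygon therefore gives
\[v(\phi'(0))=\sum_{x\in\ker(\phi),\ x\neq0}v(x).\]
Thus the norm is determined by the function $v$ on $\mathbf F[p^\infty]$.

Put $\psi(t)=\min_i(v(u_i)+p^it)$. This increasing bijection of $(0,\infty)$ depends only on $\nu$, and $[p]$ maps the disc $\{v\geq t\}$ onto $\{v\geq\psi(t)\}$. Choose a basis $x_{1,0},\dots,x_{n,0}$ of $\mathbf F[p]$ adapted to the subgroups $\{v\geq t\}$. Up to order, the valuations $t_i=v(x_{i,0})$ depend only on $\nu$. Choose $x_{i,k}$ inductively, with $[p](x_{i,k})=x_{i,k-1}$ and $v(x_{i,k})\geq\psi^{-k}(t_i)$. We claim that the torsion points of valuation at least $t$ form the subgroup generated by the $x_{i,k}$ with $\psi^{-k}(t_i)\geq t$. Indeed, if $x$ is such a point, then by induction on its order, $[p](x)$ is a combination of the $x_{i,k}$ with $\psi^{-k}(t_i)\geq\psi(t)$. Subtracting from $x$ the same combination of the $x_{i,k+1}$ leaves a point of $\mathbf F[p]$ of valuation at least $t$.

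So, in the resulting basis of $T_p\mathbf F$, the function $v$ and hence the norm depend only on $\nu$. The induced map on $\cN$ is continuous because the Gauss points with $v(u_i)=\nu_i$ give a continuous section of $\nu$ into the Berkovich space of $\LT$.
\end{proof}

For the rest of the paper, $\rho$ denotes a finite-dimensional $\Q_p$-representation of $S_n$ with open kernel and with $\rho^{S_n}=0$, and $\rho^+$ is a stable lattice in it.

\begin{Thm}\label{local}
For every open subset $O$ of $\cN$,
\[H^\ast([\nu^{-1}(O)/S_n];\cO\otimes\rho)=0.\]
\end{Thm}

\begin{proof}
Let $c\in\cN$ have rational coordinates, and let $\Sigma\subset\{1,\dots,n-1\}$ be the set of indices at which its polygon has a break. For small rational $\eta>0$, the condition $\max_i|\nu_i-c_i|\leq\eta$ is equivalent to
\begin{equation}\label{box}
v(u_i)\geq c_i-\eta\ \text{ for all }i,\qquad v(u_i)\leq c_i+\eta\ \text{ for }i\in\Sigma.
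\end{equation}
The lower bounds correspond because $c-\eta$ is convex. Given those, every chord passing over a break $p^i$ lies above $c_i+\eta$, so $\nu_i\leq c_i+\eta$ forces $\nu_i=v(u_i)$. The upper bounds on the remaining $\nu_i$ follow by convexity. The smallness condition on $\eta$ is locally uniform among polygons with the same $\Sigma$. Hence $O$ is a union of open balls with such centers and radii. By the \v Cech spectral sequence, we may assume that $O$ is a nonempty finite intersection of these balls.

Then $\nu^{-1}(O)$ is an increasing union of $S_n$-stable affinoids $Z_k$. By (\ref{box}), each is a product of closed discs and annuli, with the bounds for $Z_k$ strictly inside those for $Z_{k+1}$. If $u_i$ is the coordinate of an annulus, then $v(u_i)=\nu_i$ is $S_n$-invariant. Termwise integration of Laurent series shows that the image of $H^\ast_{\dR}(Z_{k+1})$ in $H^\ast_{\dR}(Z_k)$ is generated as an $L$-algebra by the classes $\dlog u_i$ of these coordinates. For $g\in S_n$, the unit $g(u_i)/u_i$ has absolute value $1$ everywhere. Its dominant monomial is therefore constant, so it is a constant times a function whose logarithm converges. Thus $S_n$ acts trivially on this image.

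Apply (\ref{algebroid}), using (II). The filtration on the abutment has $n$ steps, so $S_n$ acts unipotently on the image of
\[H^\ast(\fg;\cO(Z_{k+n}))\longrightarrow H^\ast(\fg;\cO(Z_k)).\]
It acts through a finite quotient, and so it acts trivially. Since $\rho^{S_n}=0$, Remark \ref{rational} shows that the tower $\{H^\ast_c(S_n;\cO(Z_k)\otimes\rho)\}_k$ is pro-zero. The theorem now follows from (\ref{affinoid}), with coefficients in $\rho$, and the Milnor sequence.
\end{proof}

\begin{Rk}
Taking $O=\cN$ gives a statement about all rigid functions on $\LT$. Theorem \ref{main} is about the ring $A[1/p]$ of bounded functions. In (\ref{cech}), this is the difference between inverting $p$ before and after forming the product.
\end{Rk}

\section{The proof of Theorem \ref{main}}\label{sec:main}

Fix $\sigma$ and a sector, and let $\fg=M_n(\Q_p)$. Choose an open normal subgroup $N$ of $S_n$ that acts trivially on $\rho$. The affinoid $X_\delta=\cM(\sigma,\delta)/N$ is finite \'etale over $\cH(\sigma,\delta)$, and $S_n/N\times\fa_\sigma^\times$ acts on it. Put
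\[V_\delta^+=(\cO^+(X_\delta)\otimes\rho^+)^{S_n},\qquad V_\delta=V_\delta^+[1/p].\]

\begin{Lem}\label{eachy}
For each $y$ and each $\delta>\delta'$, the map $H^\ast_c(H_y;V_\delta)\to H^\ast_c(H_y;V_{\delta'})$ is zero.
\end{Lem}

\begin{proof}
Translate $(\sigma,y)$ to $(\sigma',x_0)$. Let $O'\subset\cB$ be the open set on which the barycentric coordinates at all vertices of $\sigma'$ exceed $1-\delta$, and put $Z=(r\pi)^{-1}(O')$. Then $\cM(\sigma',\delta')\subset Z\subset\cM(\sigma',\delta)$. The translates of $O'$ by $K/K_{\sigma'}$ are disjoint, so Lemma \ref{fargues} identifies $Z/K_{\sigma'}$ with $\nu^{-1}(O)$ for an open set $O\subset\cN$. By (\ref{affinoid}), our map tensored with $\Lambda(\varepsilon)$ factors through the group in Theorem \ref{local}.
\end{proof}

The following strengthening of Lemma \ref{eachy} is the main step of the paper.

\begin{Thm}\label{uniform}
For $\delta>\delta'$, there is a $c$ such that $p^c$ kills the map
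\[H^\ast_c(H_y;V^+_\delta)\longrightarrow H^\ast_c(H_y;V^+_{\delta'})\]
for every $y$ in the sector.
\end{Thm}

\begin{proof}
Put $k=2^{n^2}$ and choose $\delta=\delta_0>\dots>\delta_k=\delta'$. Write $V_i$ for $V_{\delta_i}$. By Lemma \ref{analytic}, we can choose $a$ so that every $V_i^+$ is $(\fa_\sigma,a)$-analytic, and hence $(\fh_y,a)$-analytic for all $y$. Let $J=1+p^{a+2}\fa_\sigma$, and let $B$ be the group of upper triangular matrices in $\fa_\sigma^\times$. Then $B\subset H_y$ for every $y$.

\smallskip
\emph{Step 1: splitting the Lie algebra complex.} Let
\[\mathbf N=\Bigl\{\mathbf n(z)=1+\sum_{i<n}z_iE_{in}\Bigr\},\]
with Lie algebra $\fn$, so that $\fg=\fn\oplus\fq$. The group $\mathbf N$ acts simply transitively on the affine chart $\{[z_1:\dots:z_{n-1}:1]\}$ of $\GL_n/Q$. This chart contains $\cH$, because its complement is a rational hyperplane.

For $X$ \'etale over $\GL_n/Q$, the right Maurer-Cartan form identifies $C^\ast(\fg;\cO(X))$ with the complex of right $Q$-invariant differential forms on $X\times_{\GL_n/Q}\GL_n$. Over our chart, the section $\mathbf n(z)$ identifies this space with $X\times Q$. Therefore
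\begin{equation}\label{split}
C^\ast(\fg;V_i)\cong R_i\otimes C^\ast(\fq;\Q_p),\qquad R_i=(\Omega^\ast(X_{\delta_i})\otimes\rho)^{S_n},
\end{equation}
as complexes, compatibly with restriction. Write $b\in B$ as $\mathbf n'm$, with $\mathbf n'\in\mathbf N$ and $m\in\GL_{n-1}\times\GL_1$. Since $b\cdot\mathbf nq=(\mathbf n'm\mathbf nm^{-1})(mq)$, the isomorphism (\ref{split}) is $B$-equivariant, where $b$ acts naturally on $R_i$ and through the coadjoint action of the constant matrix $m$ on $C^\ast(\fq;\Q_p)$.

We have $p^a\fh_y=\fn_0\oplus\fq_y$, where $\fq_y=p^a\fh_y\cap\fq$, and $\fn_0=p^a\fa_\sigma\cap\fn$ is independent of $y$. The complex $R_i^+=C^\ast(\fn_0;V_i^+)$ is a $B$-stable lattice in the de Rham complex $R_i$. The Maurer-Cartan form at $\mathbf nq$ is
\[\mathrm{Ad}(\mathbf n)(\mathbf n^{-1}d\mathbf n+dq\,q^{-1}),\]
so, up to signs, (\ref{split}) is the change of basis given by the exterior powers of $\mathrm{Ad}(\mathbf n(z))$. The matrices $\mathbf n(z)^{\pm1}$ are upper triangular with bounded entries. A fixed power of $p$ therefore multiplies them into the ring $\fh_y\otimes\cO^+(\cH(\sigma,\delta))$, for every $y$. It follows that, under (\ref{split}), the lattices
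\begin{equation}\label{lattices}
C^\ast(p^a\fh_y;V_i^+)\qquad\text{and}\qquad R_i^+\otimes C^\ast(\fq_y;\Z_p)
\end{equation}
are commensurable, uniformly in $y$.

\smallskip
\emph{Step 2: one bound on de Rham cohomology.} Choose a single $y$ in the sector with all gaps $y_{j+1}-y_j$ at least $a+3$. Then $B\subset H_y\subset BJ$. Since $J$ acts trivially on $H^\ast(\fg;V_i)$,
\[H^\ast_c(H_y;V_i)=H^\ast(\fg;V_i)^B.\]
By (\ref{split}), $H^\ast(R_i)$ is a natural $B$-equivariant summand of $H^\ast(\fg;V_i)$. So Lemma \ref{eachy} shows that $H^\ast(R_i)^B\to H^\ast(R_{i+1})$ is zero.

Let $e\in\Z[B]$ be the sum of a set of representatives for $B/(B\cap J)$. It maps $H^\ast(R_i)$ into $H^\ast(R_i)^B$. By Lemma \ref{ghost}(i), a power of $p$ kills the maps
\begin{equation}\label{onebound}
\mathrm{res}\circ e\colon H^\ast(R_i^+)\longrightarrow H^\ast(R_{i+1}^+),\qquad0\leq i<k.
\end{equation}
This statement no longer involves $y$.

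\smallskip
\emph{Step 3: all $y$ at once.} For any $y$ in the sector, $C^\ast(\fq_y;\Z_p)$ is the direct sum of its weight subcomplexes for the diagonal torus. The set of weights is independent of $y$. If $\mu\neq0$ is a weight, choose $j$ with $\mu(E_{jj})\neq0$. Contraction with $p^aE_{jj}\in\fq_y$ shows, by Cartan's formula, that $p^a\mu(E_{jj})$ is null-homotopic on the subcomplex of weight $\mu$.

Since $B$ acts through upper triangular matrices, a suitable ordering of the weights gives a $B$-stable filtration whose graded pieces are the weight subcomplexes. On the graded piece of weight zero, $B$ acts trivially, and we refine this step by cohomological degree. Tensoring with $R_i^+$ gives a filtration of $R_i^+\otimes C^\ast(\fq_y;\Z_p)$ with at most $k$ steps. Each graded piece either has uniformly torsion cohomology, or is $B$-equivariantly a finite sum of shifts of $R_i^+$. By (\ref{onebound}) and Lemma \ref{ghost}(ii), the map
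\[\mathrm{res}\circ e^k\colon H^\ast(R_0^+\otimes C^\ast(\fq_y;\Z_p))\longrightarrow H^\ast(R_k^+\otimes C^\ast(\fq_y;\Z_p))\]
is killed by a power of $p$ that is independent of $y$.

On $B$-invariant classes, $e$ is multiplication by $[B:B\cap J]$. So, by (\ref{lattices}) and Theorem \ref{lazard}, restriction from $H^\ast_c(\Gamma_y;V_0^+)^B$ to $H^\ast_c(\Gamma_y;V_k^+)$ is uniformly torsion. Classes coming from $H_y$ are $B$-invariant, and $[H_y:\Gamma_y]$ is bounded. Applying the transfer from $\Gamma_y$ to $H_y$ completes the proof.
\end{proof}

\begin{Cor}\label{vanishing}
$H^\ast_c(S_n;A\otimes\rho^+)[1/p]=0$.
\end{Cor}

\begin{proof}
Consider families of groups $M_{y,\delta}$ with restriction maps for decreasing $\delta$. Call such a family \emph{negligible} if, for all $\delta>\delta'$, the maps $M_{y,\delta}\to M_{y,\delta'}$ are uniformly torsion. Negligible families are closed under subobjects and quotients. They are also closed under extensions, as one sees by inserting a third value between $\delta$ and $\delta'$.

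Apply (\ref{tworows}) to the action of $S_n/N\times H_y$ on $X_\delta$, with $\cE=\cO^+\otimes\rho^+$. Up to uniform isogeny, the $E_2$-term consists of two copies of $H^\ast_c(H_y;V_\delta^+)$. By Theorem \ref{uniform}, the groups (\ref{factor}), for $U=S_n$, are therefore negligible in each degree. Because the bounds are uniform, the products in (\ref{cech}) are negligible, and so is the abutment. The restriction maps on the abutment are identities, so in each degree it is killed by a power of $p$. Now use (\ref{ball}).
\end{proof}

We can now prove Theorem \ref{main}. A continuous $W(\F_{p^n})$-linear retraction $W\to W(\F_{p^n})$ makes $\pi_0(E_n)$ an $S_n$-equivariant summand of $A$. Hence Corollary \ref{vanishing} also holds with $\pi_0(E_n)$ in place of $A$. Given $U$, choose $N\vartriangleleft_oG_n$ contained in $U\cap S_n$, and take $\rho=\Q_p[S_n/N]/\Q_p$. Shapiro's lemma and Galois descent give $G_n$-equivariant isomorphisms
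\begin{align*}
H^\ast_c(N;\pi_0(E_n))[1/p]&\cong H^\ast_c(S_n;\pi_0(E_n))[1/p]\\&\cong W(\F_{p^n})\otimes_{\Z_p}H^\ast_c(G_n;\pi_0(E_n))[1/p].
\end{align*}
Taking $U/N$-invariants, we obtain
\begin{equation}\label{algebraic}
H^\ast_c(U;\pi_0(E_n))[1/p]\cong W(k_U)\otimes_{\Z_p}H^\ast_c(G_n;\pi_0(E_n))[1/p].
\end{equation}

The multiplicative spectral sequence
\begin{equation}\label{DHss}
H^s_c(U;\pi_t(E_n))\Longrightarrow\pi_{t-s}(E_n^{hU})
\end{equation}
of \cite{DH} has a horizontal vanishing line on a finite page, by the Hopkins-Ravenel theorem (see \cite[Sections 4 and 10]{Mathew}). We may therefore invert $p$ in it. A central element $z\in U\cap\Z_p^\times$ acts on $\pi_{2j}(E_n)$ by $z^{\pm j}$ and acts trivially on cohomology, so only the terms with $t=0$ remain. Thus $\Q\otimes\pi_0(E_n^{hU})=W(k_U)[1/p]$, and by (\ref{algebraic}) the multiplication map
\[W(k_U)\otimes_{\Z_p}\pi_\ast(L_{K(n)}(S^0))[1/p]\longrightarrow\pi_\ast(E_n^{hU})[1/p]\]
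is an isomorphism. The source is computed by \cite[Theorem A]{BSSW}. Passing to the colimit gives the statement about $F_n$.

Finally, each $E_2^{s,t}$ in (\ref{DHss}) is a profinite $\Z_p$-module of finite rank. A profinite abelian torsion group has finite exponent, by Baire's theorem, so $p^cE_2^{s,t}$ is finitely generated for some $c$. This property passes to subquotients and extensions, and hence to $\pi_t(E_n^{hU})$. The proof of Theorem \ref{main} is complete.

\begin{Rk}\label{infinite}
The factor $p^c$ cannot be omitted. Let $n=2$, and let $U$ be the Sylow pro-$p$ subgroup of $S_2$. Then $g(u_1)\equiv u_1$ modulo $(p,u_1^2)$ for $g\in U$, so all the elements $u_1^{-p^j}$ are invariant in $\F_{p^2}((u_1))/\F_{p^2}\llbracket u_1\rrbracket$. The only invariants in the field $\F_{p^2}((u_1))$ are constants, since $U$ acts through an infinite group. Hence $H^1_c(U;\pi_0(E_2)/p)$ is infinite. For $p\geq5$, (\ref{DHss}) collapses, so some homotopy group of $E_2^{hU}$ is not finitely generated. A related phenomenon for $p$-adic spheres is discussed in \cite[Section 15]{HS}.
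\end{Rk}

\section{The proof of Theorem \ref{picard}}\label{sec:picard}

Let $\cK=\Omega^{n-1}_{A/W}$ be the module of continuous top forms. It is generated by $\kappa=du_1\wedge\dots\wedge du_{n-1}$, and we write $g(\kappa)=J_g\kappa$ for $g\in S_n$. For $s\in\Z_p$, let $\cK^s$ be the free $A$-module on a symbol $\kappa^s$, with $g(\kappa^s)=\langle J_g\rangle^s\kappa^s$. Here $\langle-\rangle$ is the projection of $A^\times$ onto the principal units. Thus $\cK^1$ differs from $\cK$ by a character of finite order. We define $\omega^\lambda$, for $\lambda\in\Z_p$, in the same way from $\omega=\omega_{\mathbf F}$. All these modules are defined over $\pi_0(E_n)$.

The Kodaira-Spencer isomorphism is $\Omega^1_{A/W}\cong\omega_{\mathbf F}\otimes\omega_{\mathbf F^\vee}$. By (\ref{HT}), the pullback to $\cM$ of the tangent bundle of $\cH$ is $\omega_{\mathbf F}\otimes\omega_{\mathbf F^\vee}\otimes\cO(-1)$. Taking determinants gives an $(S_n\times K)$-equivariant isomorphism
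\begin{equation}\label{KS}
\cK\otimes_A\cO\cong\pi^\ast(\Omega^{n-1}_{\cH})^{-1}(n-1).
\end{equation}
The right-hand side is $G$-equivariant. In the coordinates of a sector, put $\theta=(dz_1\wedge\dots\wedge dz_{n-1})^{-1}$. For $g$ as in (\ref{factor}), put $\kappa_y=g^\ast\kappa$. This is an $H_y$-invariant generator of the right-hand side of (\ref{KS}) over $\cM(\sigma,\delta)$.

\begin{Lem}\label{canonical}
$H^\ast_c(S_n;\cK\otimes\rho^+)[1/p]=0$, and $H^{n-1}_c(S_n;\cK)[1/p]\neq0$.
\end{Lem}

\begin{proof}
The integral Hodge-Tate maps of $\mathbf F$ and $\mathbf F^\vee$ have cokernels killed by $p^2$ (see \cite[Th\'eor\`eme II.1.1]{FGL}). So, under (\ref{KS}), $\cK\otimes\cO^+$ is commensurable on all of $\cM$ with the lattice defined by the model $\mathbb P^{n-1}_{\Z_p}$. For the translate of the latter lattice by $g$, the norm of $\theta$ is a constant depending on $y$, times
\[\bigl(\max_ip^{y_i}|z_i|\bigr)^{-n},\qquad\text{where }z_n=1.\]
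Each $|z_i|$ is bounded above and away from zero on $\cH(\sigma,\delta)$. Hence, after rescaling by a power of $p$ depending only on $y$, the lattices $\cO^+\kappa_y$ are uniformly commensurable with $\cO^+(n-1)\theta$.

Apply (\ref{tworows}) with $m=n-1$. The factor $\Omega^{n-1}$ in (IV) cancels the factor $(\Omega^{n-1})^{-1}$ in (\ref{KS}). So, with coefficients in $\rho^+$, the $E_2$-term again consists, up to uniform isogeny, of two copies of $H^\ast_c(H_y;V_\delta^+)$. The proof of Corollary \ref{vanishing} now gives the first assertion.

For the second, let $\alpha\in H^1_c(S_n;\Omega^1_{A/W})$ be the class of $g\mapsto\dlog J_g$. We show that $\alpha^{n-1}$ is not torsion. Restrict to a small polydisc about the origin of $\LT$, and pass to Lie algebra cohomology as in Remark \ref{rational}. Use (II) to obtain affine coordinates $w_1,\dots,w_{n-1}$ centered at the origin. Then $\alpha$ becomes, up to sign, the class of $Y\mapsto d(\mathrm{div}\,Y)$, with the divergence taken in these coordinates. The vector fields $Y_i=w_i\sum_jw_j\partial/\partial w_j$ span an abelian subalgebra of $\mathfrak{gl}_n(L)$ that acts trivially on the fibers of $\Omega^\ast$ at the origin, and $d(\mathrm{div}\,Y_i)=n\,dw_i$. On this subalgebra and at this point, $\alpha^{n-1}$ is therefore a nonzero top cochain with trivial coefficients. Such a cochain is not a coboundary.
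\end{proof}

\begin{Thm}\label{weights}
If $s\in\Z_p\smallsetminus\{0,1\}$, then $H^\ast_c(U;\cK^s)[1/p]=0$ for every open subgroup $U$ of $S_n$.
\end{Thm}

\begin{proof}
By transfer, we may assume that $U$ is pro-$p$, so that $J_g=\langle J_g\rangle$ for $g\in U$. Fix $\sigma$, a sector and $\delta$. Let $L'=L(\mu_{p^2})$, let $L_\infty$ be the completion of $L(\mu_{p^\infty})$, and let $\Delta\cong1+p^2\Z_p$ be its Galois group over $L'$. Put
\[X=(\cM(\sigma,\delta)/U)_{L'},\qquad\widetilde X=\cM(\sigma,\delta)_{L_\infty}.\]
Then $\widetilde X\to X$ is a torsor under $U\times\Delta$. The stack $[X/\Gamma_y]$ is finite \'etale, of bounded degree, over the stack in (\ref{factor}). By (\ref{ball}) and (\ref{cech}), it is enough to show that the groups $H^j([X/\Gamma_y];\cO^+\kappa_y^s)$ are uniformly torsion, for some fixed $a$.

\smallskip
\emph{Step 1: a good generator.} Write $\kappa_y=f\theta t^{n-1}$, where $t$ generates $\Z_p(1)$ and $f\in\cO(\widetilde X)^\times$. Call a function $w$ a \emph{principal unit} if $|w-1|<1$ everywhere. The group $U\times\Delta$ multiplies $f$ by principal units.

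Adjoin to $\widetilde X$ the $p$-power roots of toric coordinates on $X$. We obtain an affinoid perfectoid torsor over $X$ under a pro-$p$ group, in which the functions of finite level are dense \cite[Section 4]{Hodge}. So $f$ agrees, up to a principal unit, with a unit on a Galois cover of $X$ of some degree $p^k$. Let $h\in\cO(X)^\times$ be the norm of that unit. Then $w=f^{p^k}/h$ is a principal unit on $\widetilde X$. Write $s=b_0+p^kb$, with $b_0\in\Z$ and $b\in\Z_p$.

The group of functions $|h'|$, for $h'\in\cO(X)^\times$, is finitely generated. Indeed, such a function is determined by its values on the Shilov boundary, which is a finite set of discretely valued points. Write $|h|$ in terms of fixed generators and round the exponents of $|h|^{b_0/p^k}$. This gives $h'\in\cO(X)^\times$ for which $|h'|\,|h|^{-b_0/p^k}$ is bounded above and away from zero, independently of $y$. Set
\[\xi=h'f^{-b_0}w^{-b}\kappa_y^s.\]
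Then $\cO^+\xi$ and $\cO^+\kappa_y^s$ are uniformly commensurable. The group $U$ multiplies $f$ and $\kappa_y$ by the same cocycle, so it fixes $\xi$. The group $\Delta$ acts on $f$ by $\chi^{1-n}$, so it acts on $\xi$ by $\chi^{(n-1)s}$. Thus $\cO^+\xi\cong\cO^+((n-1)s)$ as sheaves on $X$.

\smallskip
\emph{Step 2: the action of $\Gamma_y$.} Suppose that $\cO^+(X)$ is $(\fa_\sigma,a_0)$-analytic. Let $Y\in p^{a_0+2}\fa_\sigma$, and let $h''$ be any unit of $\cO(X)$. The series $\exp(TY)(h'')/h''$ is a unit of $\cO(X)\langle T\rangle$ with constant term $1$. Its other coefficients therefore have absolute value less than $1$ at every point, and all its $\Z_p$-powers lie in $\cO^+(X)\langle T\rangle$. This bound is independent of $h''$. Fix $a\geq a_0+2$ large enough that, for $Y\in p^a\fa_\sigma$, the same holds for $\exp(TY)(\theta)/\theta$, and $\exp(TY)$ acts integrally on the $dz_i$. For $x\in\Gamma_y$, the invariance of $\kappa_y$ gives
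\begin{equation}\label{cocycle}
\frac{x(\xi)}{\xi}=\Bigl(\frac{x(\theta)}{\theta}\Bigr)^{s}\Bigl(\frac{x(h)}{h}\Bigr)^{b}\,\frac{x(h')}{h'}.
\end{equation}
So $\Gamma_y$ preserves $\cO^+\xi$. If $(n-1)s\notin\{0,\dots,n-1\}$, then (IV) and (\ref{tworows}) finish the proof.

\smallskip
\emph{Step 3: the remaining weights.} Suppose that $s=m/(n-1)$ for an integer $m$ with $0<m<n-1$. In particular $s\notin\Z$. Let $M_y$ be the $\cO^+(X)$-span of the elements $dz_{i_1}\wedge\dots\wedge dz_{i_m}\cdot\xi$. By (\ref{cocycle}) and the choice of $a$, it is $(\fh_y,a)$-analytic. By (\ref{tworows}) and Theorem \ref{lazard}, it suffices to show that $H^\ast(p^a\fh_y;M_y)$ is uniformly torsion.

Extend the action of $\fg$ on $M_y[1/p]$ to the Lie algebroid $\fg\otimes\cO(X)$, and consider
\[Y=\mathrm{Ad}(\mathbf n(z))E_{11}=E_{11}-z_1E_{1n}.\]
It kills the vector $(z_1,\dots,z_{n-1},1)$, so its image in the tangent bundle is zero. Since $Y$ is upper triangular, the contraction $\iota_Y$ is bounded on $C^\ast(p^a\fh_y;M_y)$, uniformly in $y$.

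By Cartan's formula, $\mathcal L_Y=d\iota_Y+\iota_Yd$ is the $\cO(X)$-linear operator induced by the action of $Y$ on $M_y[1/p]$ and by the algebroid bracket with $Y$. That bracket is zero on the tangent bundle and is $\mathrm{ad}(Y)$ on the isotropy bundle, so its eigenvalues are fixed integers. In (\ref{cocycle}), the factors involving $h$ and $h'$ contribute nothing to the action of $Y$, because $Y$ kills functions. Up to an overall sign, $Y$ acts on $dz_1$ by $1$, on the other $dz_i$ by $0$, and on $\theta$ by $-1$. Hence the eigenvalues of $\mathcal L_Y$ are elements of $\pm s+\Z$ that do not depend on $y$ or on the point of $X$. None of them is zero. By the Cayley-Hamilton theorem, a fixed nonzero scalar equals $\mathcal L_Y$ times a fixed polynomial in $\mathcal L_Y$. This scalar is therefore null-homotopic by a uniformly bounded homotopy, as required.
\end{proof}

Now let $X$ be as in Theorem \ref{picard}. Each nonzero graded piece $M_t$ of its Morava module is free of rank one over $\pi_0(E_n)$. There is a spectral sequence
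\[H^s_c(G_n;M_t)\Longrightarrow\pi_{t-s}(X),\]
which, like (\ref{DHss}), has a horizontal vanishing line on a finite page. By Galois descent, $H^\ast_c(S_n;M_t)\cong W(\F_{p^n})\otimes H^\ast_c(G_n;M_t)$, and $M_t$ is determined by its restriction to $S_n$.

Since $(n,p)\neq(2,2)$, \cite[Theorems C and D]{Pic} and the description of generators given there show that the group of such modules is topologically generated by $\omega$ and the characters $G_n\xrightarrow{\det}\Z_p^\times\to\Z_p^\times$. By \cite{GH}, $\cK$ is $\omega^{\otimes n}$ twisted by the determinant. So, as a module with $S_n$-action,
\[M_t\cong\omega^\lambda\otimes\cK^s\otimes\vartheta,\]
where $\lambda,s\in\Z_p$ and $\vartheta\colon S_n\to W(\F_{p^n})^\times$ has finite order.

Suppose that $H^\ast_c(S_n;M_t)[1/p]\neq0$. The center $\Z_p^\times$ acts trivially on $\cK$ and by a character of infinite order on $\omega$, so $\lambda=0$. This can happen for at most one $t$, and hence the rationalized spectral sequence collapses. Theorem \ref{weights}, applied to $U=\ker(\vartheta)$, gives $s\in\{0,1\}$. Thus $M_t$ is the unit module or $\cK$, twisted by a character of finite order. Corollary \ref{vanishing} and Lemma \ref{canonical}, applied to the $\Q_p$-representation underlying this character, show that the character is trivial.

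Conversely, the unit module has nonzero rational cohomology. So does $\cK$, by Lemma \ref{canonical}, since the class $\alpha$ is defined over $\pi_0(E_n)$. By \cite{HG,Strickland}, the Morava module of $I_n$ is a shift of $\cK\otimes\pi_\ast(E_n)$. This proves Theorem \ref{picard}.

\section{The proof of Theorem \ref{cuspidal}}\label{sec:cuspidal}

Let $\tau^+$ be a $K$-stable lattice in $\tau$. Fix $\sigma$, a sector and $\delta$, and put $X=\cM(\sigma,\delta)/U$. Translation by $g$, as in (\ref{factor}), turns $\tau^+$ into a representation $\tau_y^+$ of $\fa_y^\times$. Choose $a\geq m$ such that $\cO^+(X)$ is $(\fa_\sigma,a)$-analytic. Then $\Gamma_y$ acts trivially on $\tau^+_y$.

\begin{Lem}\label{far}
The groups $H^\ast_c(H_y;\cO^+(X)\otimes\tau_y^+)$ are uniformly torsion for $y$ outside a finite subset of the sector.
\end{Lem}

\begin{proof}
For all but finitely many $y$, there is an $i$ with $y_{i+1}-y_i\geq a+3$. Let $N_y$ be the group of matrices $1+Y$, where $Y\in\fa_y$ is supported in the positions $(j,k)$ with $k\leq i<j$. This is the intersection of $\fa_y^\times$ with a unipotent radical, so $(\tau^+_y)^{N_y}=0$. Each such $Y$ lies in $p^{a+2}\fa_\sigma$, so $N_y\subset H_y$.

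On $C^\ast(p^a\fh_y;\cO^+(X))$, the element $1+Y=\exp(Y)$ acts as $\exp(\mathcal L_Y)$. Here $\mathcal L_Y$ is the sum of two commuting integral operators: the coadjoint action, whose $(2n^2+1)$st power is zero, and the action on $\cO^+(X)$, which is divisible by $p^2$. Hence the series in
\[\exp(\mathcal L_Y)-1=(d\iota_Y+\iota_Yd)\sum_{k\geq1}\frac{\mathcal L_Y^{k-1}}{k!}\]
converges to a uniformly bounded chain map. Also $p^a\iota_Y$ is integral. By Theorem \ref{lazard}, there is therefore a $c$, independent of $y$, such that $N_y$ acts trivially on $p^cH^\ast_c(\Gamma_y;\cO^+(X))$.

The norm element of the finite group $N_y/(N_y\cap\Gamma_y)$ is zero on $\tau_y^+$. So $p^c$ times the order of this group kills the $N_y$-invariants of $H^\ast_c(\Gamma_y;\cO^+(X))\otimes\tau_y^+$. This order and $[H_y:\Gamma_y]$ are bounded, and the lemma follows by transfer.
\end{proof}

By Lemma \ref{far} and (\ref{tworows}), all but finitely many factors of (\ref{cech}), for $\cE=\cO^+\otimes\tau^+$, are uniformly torsion. So inverting $p$ commutes with the products, and
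\begin{equation}\label{bounded}
H^\ast([\cM/(U\times K)];\cO^+\otimes\tau^+)[1/p]\cong H^\ast([\cM/(U\times K)];\cO\otimes\tau).
\end{equation}

The ring $A_m$ is finite free over $A$, and it is \'etale after inverting $p$. Its discriminant thus divides a power of $p$, so $A_m\otimes_A\cO^+$ is isogenous to the direct image of $\cO^+$ under $\LT_m\to\LT$. By (\ref{ball}), the left-hand side of (\ref{bounded}) is
\[(H^\ast_c(U;A_m)\otimes\tau)^K\otimes\Lambda(\varepsilon).\]

To compute the right-hand side, exhaust $\LT$ by the $S_n$-stable polydiscs $Z_k^0=\{v(u_i)\geq1/k\}$, and let $Z_k\subset\LT_m$ be their preimages. Now take $\fg=D$. The tower $\{H^\ast_{\dR}(Z_k^0)\}_k$ is pro-isomorphic to $L$. By (\ref{algebroid}), the edge map
\[\lim_kH^\ast(\fg;\cO(Z_k^0))\longrightarrow L\otimes H^\ast(\fq)\]
is an $S_n$-equivariant isomorphism. Pull these classes back to $Z_k$. The Leray-Hirsch argument for (\ref{algebroid}) then gives compatible $(S_n\times K)$-equivariant isomorphisms
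\[H^\ast(\fg;\cO(Z_k))\cong H^\ast_{\dR}(Z_k)\otimes H^\ast(\fq).\]
The map $H^\ast_{\dR}(Z_{k+1})\to H^\ast_{\dR}(Z_k)$ factors through the overconvergent de Rham cohomology of $Z_k$, which is finite-dimensional \cite{GK}. So these towers are Mittag-Leffler. By Remark \ref{rational} and (\ref{affinoid}), the right-hand side of (\ref{bounded}) is
\[(H^\ast_{\dR}(\LT_m)\otimes\tau)^{U\times K}\otimes H^\ast(\fq)\otimes\Lambda(\varepsilon).\]

Under these identifications, (\ref{bounded}) is the identity of $\Lambda(\varepsilon)$ tensored with the map induced by the restrictions $A_m\to\cO(Z_k)$. The latter map is therefore an isomorphism, and it is natural in $U$. Finally, $H^\ast(\fq)\cong H^\ast(\mathfrak{gl}_1\times\mathfrak{gl}_{n-1})$, because the center of the Levi factor acts with nonzero weight on each positive exterior power of the nilradical. This completes the proof of Theorem \ref{cuspidal}.

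\begin{Rk}\label{BV}
Let $\overline E_n$ be the Lubin-Tate spectrum over $\overline{\F}_p$, and let $V=(\Z/p)^n$. By \cite{HKR}, $\overline E_n^{\,0}(BV)[1/p]$ is the ring of functions on $\mathrm{Hom}(V^\ast,\mathbf F[p])$ over $A[1/p]$. The injective homomorphisms contribute $A_1[1/p]$. The other factors contain no cuspidal representation of $\GL_n(\F_p)$, since a homomorphism with nonzero kernel is fixed by a nontrivial unipotent radical. So, for $m=1$, the left-hand side of Theorem \ref{cuspidal} is
\[\bigl(\pi_{-\ast}F(BV_+,\overline E_n^{\,hU})\otimes\tau\bigr)^{\GL_n(\F_p)}.\]
Together with \cite{Junger}, the theorem thus locates the depth zero Jacquet-Langlands correspondence, restricted to $S_n\times K$, in the rational cohomology of $BV$ with coefficients in the Galois extensions of the $K(n)$-local sphere.
\end{Rk}

\begin{thebibliography}{99}

\bibitem{BSSW}
T. Barthel, T. M. Schlank, N. Stapleton and J. Weinstein,
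\newblock On the rationalization of the $K(n)$-local sphere,
\newblock arXiv:2402.00960.

\bibitem{Pic}
T. Barthel, T. M. Schlank, N. Stapleton and J. Weinstein,
\newblock On Hopkins' Picard group,
\newblock arXiv:2407.20958.

\bibitem{Bourbaki}
N. Bourbaki,
\newblock {\em Groupes et alg\`ebres de Lie, Chapitres 2 et 3} (Hermann, Paris, 1972).

\bibitem{CDN}
P. Colmez, G. Dospinescu and W. Nizio\l,
\newblock Cohomologie $p$-adique de la tour de Drinfeld: le cas de la dimension 1,
\newblock {\em J. Amer. Math. Soc.} 33 (2020), 311--362.

\bibitem{DL}
D. G. Davis and T. Lawson,
\newblock A descent spectral sequence for arbitrary $K(n)$-local spectra with explicit $E_2$-term,
\newblock arXiv:1209.2105.

\bibitem{DH}
E. S. Devinatz and M. J. Hopkins,
\newblock Homotopy fixed point spectra for closed subgroups of the Morava stabilizer groups,
\newblock {\em Topology} 43 (2004), 1--47.

\bibitem{DRC}
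G. Dospinescu and J. E. Rodr\'iguez Camargo,
\newblock A Jacquet-Langlands functor for $p$-adic locally analytic representations,
\newblock arXiv:2411.17082.

\bibitem{Drinfeld}
V. G. Drinfeld,
\newblock Elliptic modules,
\newblock {\em Math. USSR-Sb.} 23 (1974), 561--592.

\bibitem{Fargues}
L. Fargues,
\newblock Application de Hodge-Tate duale d'un groupe de Lubin-Tate, immeuble de Bruhat-Tits du groupe lin\'eaire et filtrations de ramification,
\newblock {\em Duke Math. J.} 140 (2007), 499--590.

\bibitem{FGL}
L. Fargues, A. Genestier and V. Lafforgue,
\newblock {\em L'isomorphisme entre les tours de Lubin-Tate et de Drinfeld}, Progr. Math., vol. 262 (Birkh\"auser, Basel, 2008).

\bibitem{GH}
B. H. Gross and M. J. Hopkins,
\newblock Equivariant vector bundles on the Lubin-Tate moduli space,
\newblock {\em Contemp. Math.} 158 (1994), 23--88.

\bibitem{GK}
E. Grosse-Kl\"onne,
\newblock Finiteness of de Rham cohomology in rigid analysis,
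\newblock {\em Duke Math. J.} 113 (2002), 57--91.

\bibitem{HG}
M. J. Hopkins and B. H. Gross,
\newblock The rigid analytic period mapping, Lubin-Tate space, and stable homotopy theory,
\newblock {\em Bull. Amer. Math. Soc.} 30 (1994), 76--86.

\bibitem{HKR}
M. J. Hopkins, N. J. Kuhn and D. C. Ravenel,
\newblock Generalized group characters and complex oriented cohomology theories,
\newblock {\em J. Amer. Math. Soc.} 13 (2000), 553--594.

\bibitem{HMS}
M. J. Hopkins, M. Mahowald and H. Sadofsky,
\newblock Constructions of elements in Picard groups,
\newblock {\em Contemp. Math.} 158 (1994), 89--126.

\bibitem{HS}
M. Hovey and N. P. Strickland,
\newblock Morava $K$-theories and localisation,
\newblock {\em Mem. Amer. Math. Soc.} 139(666) (1999).

\bibitem{HKN}
A. Huber, G. Kings and N. Naumann,
\newblock Some complements to the Lazard isomorphism,
\newblock {\em Compos. Math.} 147 (2011), 235--262.

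\bibitem{Junger}
D. Junger,
\newblock Cohomologie de de Rham du rev\^etement mod\'er\'e de la tour de Lubin-Tate,
\newblock arXiv:2207.01006.

\bibitem{Lazard}
M. Lazard,
\newblock Groupes analytiques $p$-adiques,
\newblock {\em Publ. Math. IH\'ES} 26 (1965).

\bibitem{Mathew}
A. Mathew,
\newblock The Galois group of a stable homotopy theory,
\newblock {\em Adv. Math.} 291 (2016), 403--541.

\bibitem{OpenAI}
OpenAI,
\newblock Finite generation for the $K(n)$-local sphere,
\newblock preprint (2026), github.com/openai/math.

\bibitem{Ragimov}
S. Ragimov,
\newblock Higher semiadditive character theory,
\newblock arXiv:2607.07431.

\bibitem{RJRC}
J. Rodrigues Jacinto and J. E. Rodr\'iguez Camargo,
\newblock Solid locally analytic representations of $p$-adic Lie groups,
\newblock {\em Represent. Theory} 26 (2022), 962--1024.

\bibitem{Rognes}
J. Rognes,
\newblock Galois extensions of structured ring spectra,
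\newblock {\em Mem. Amer. Math. Soc.} 192(898) (2008).

\bibitem{SS}
A. Salch and M. Strauch,
\newblock $\ell$-adic topological Jacquet-Langlands duality,
\newblock arXiv:2311.10225.

\bibitem{Hodge}
P. Scholze,
\newblock $p$-adic Hodge theory for rigid-analytic varieties,
\newblock {\em Forum Math. Pi} 1 (2013), e1.

\bibitem{survey}
P. Scholze,
\newblock Perfectoid spaces: a survey,
\newblock in {\em Current developments in mathematics 2012} (International Press, Somerville, MA, 2013), 193--227.

\bibitem{SW}
P. Scholze and J. Weinstein,
\newblock Moduli of $p$-divisible groups,
\newblock {\em Camb. J. Math.} 1 (2013), 145--237.

\bibitem{Strickland}
N. P. Strickland,
\newblock Gross-Hopkins duality,
\newblock {\em Topology} 39 (2000), 1021--1033.

\bibitem{Tamme}
G. Tamme,
\newblock On an analytic version of Lazard's isomorphism,
\newblock {\em Algebra Number Theory} 9 (2015), 937--956.

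\bibitem{Tate}
J. T. Tate,
\newblock $p$-divisible groups,
\newblock in {\em Proceedings of a conference on local fields (Driebergen, 1966)} (Springer, Berlin, 1967), 158--183.

\end{thebibliography}
\end{document}
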